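\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\WW}{{\mathcal W}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\CA}{{\mathcal A}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\Sha}{\operatorname{III}}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Corollary}[Proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Proposition]{Definition}
\newtheorem{Example}[Proposition]{Example}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\begin{document}

\title[Small solutions of Grunwald problems]{Small solutions of Grunwald problems for solvable groups}
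\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Galois extensions of a number field with a given solvable group and given completions at a finite set of places $S$. We prove that if such an extension exists, then there is one whose discriminant is bounded polynomially in the discriminant of the ground field and the norm of $S$. The local conditions are arbitrary, and may be wildly ramified. The same result holds for embedding problems of solvable groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a number field with absolute Galois group $G_K$, and let $G$ be a finite group. A {\em Grunwald problem} for $G$ consists of a finite set $S$ of places of $K$ and, for each $v\in S$, a homomorphism $\rho_v$ from a decomposition group $D_v$ to $G$. A {\em solution} is a homomorphism $G_K\to G$ whose restriction to $D_v$ is conjugate to $\rho_v$ for all $v\in S$. A surjective solution cuts out an extension of $K$ with group $G$ and prescribed completions.

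One may ask whether a solution exists, and how large the smallest solution is. For solvable groups the first question was recently answered by Demeio \cite{De}, who showed that the Brauer--Manin obstruction is the only one. In this paper we answer the second. We write $d_K$ for the absolute value of the discriminant of $K$, and $\|S\|$ for the product of the norms of the finite places in $S$.

\begin{Theorem}\label{thm1}
Let $G$ be a finite solvable group. There is a constant $C$, depending only on $|G|$ and $[K:\Q]$, with the following property. If a Grunwald problem for $G$ has a solution, then it has a surjective solution whose field $M$ satisfies
\[ d_M\le (2\,d_K\|S\|)^C \]
and is ramified over $K$ at no more than $C$ places outside $S$.
\end{Theorem}

\begin{Corollary}\label{cor1}
If $\rho_v$ is trivial at every place of $S$ that is infinite or divides $2|G|$, then such a field $M$ always exists.
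\end{Corollary}

If every $\rho_v$ is ramified, then $d_M\ge d_K\|S\|$ for every solution. So the bound is best possible apart from the value of $C$, which we make no attempt to estimate.

In Section~\ref{sec:def} we define embedding problems and the obstruction to solving them. In Section~\ref{sec:state} we state our general result (Theorem~\ref{main}), compare it with earlier work, and reduce it to a single inductive step. Section~\ref{sec:aux} contains the lemmas by which we choose auxiliary primes, and the inductive step is carried out in Section~\ref{sec:step}. We finish in Section~\ref{sec:ex} with the proof of Corollary~\ref{cor1} and two examples.

\section{Embedding problems}\label{sec:def}

\subsection{Notation}

All homomorphisms and cochains are continuous, and cochains are normalised. We write the group $\mu$ of roots of unity additively, fix an isomorphism of abstract groups $\mu\cong\Q/\Z$, and put $A^\vee=\Hom(A,\mu)$. We abbreviate $H^i(\Gal(\Omega/K),A)$ to $H^i(\Omega/K,A)$. On a semidirect product $B\rtimes\Pi$ the projection to $B$ is a cocycle, which we call $x$.

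We use local duality, and the following parts of the Poitou--Tate theorem for a finite module $A$ (see \cite[Chapters VII, VIII]{NSW}).
\begin{itemize}
\item The groups $\Sha^2(K,A)$ and $\Sha^1(K,A^\vee)$ of everywhere locally trivial classes are dual.
\item The images of $H^1(K,A)$ and $H^1(K,A^\vee)$ in the restricted products of the local groups are exact annihilators of each other.
\item A class in $H^3(K,A)$ is zero if it is zero at the real places.
\end{itemize}
If $\mu_m\subset\Omega$ and $A$ is free over $(\Z/m)[\Gal(\Omega/K)]$, then $\Sha^2(K,A)=0$, by Shapiro's lemma and the Hasse principle for $\Br\Omega$.

Let $\alpha\in H^2(\Pi,\mu_k)$, and let $g,h\in\Pi$ commute and act trivially on $\mu_k$. We put $[g,h]_\alpha=\alpha(g,h)-\alpha(h,g)$. This is the commutator of lifts of $g$ and $h$ to the extension defined by $\alpha$. At a finite place $v$ let $F_v$ be a Frobenius element, and $\tau_v$ the generator of tame inertia given by our identification of $\mu$. Suppose that $Nv\equiv1\pmod{ke}$, and that $\theta:D_v\to\Pi$ is tame, is compatible with the actions on $\mu_k$, and has $\theta(\tau_v)^e=1$. Lifting the relation $F_v\tau_vF_v^{-1}=\tau_v^{Nv}$ gives
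\begin{equation}\label{tame}
\inv_v\theta^*\alpha=[\theta(F_v),\theta(\tau_v)]_\alpha ,
\end{equation}
up to a universal sign which we absorb into $\tau_v$.

\subsection{Adelic sections}

\begin{Definition}
An {\em embedding problem} is a surjection of finite groups $H\to\Gamma=\Gal(L/K)$. We write $N$ for its kernel and put $\GG=H\times_\Gamma G_K$. A {\em solution} is a lift $G_K\to H$, that is, a section of $\GG\to G_K$. A {\em local section} at $v$ is a section $\sigma_v$ over $D_v$. It is {\em unramified} if the map $D_v\to H$ kills inertia. An {\em adelic section} is a family $\sigma=(\sigma_v)$ of local sections, almost all unramified.
\end{Definition}

The group $\GG$ is unchanged if we enlarge $L$ to $\Omega$ and replace $H$ by $H\times_\Gamma\Gal(\Omega/K)$. We regard $G_L$ as a normal subgroup of $\GG$ centralising $N$. For $\alpha\in H^2(\GG,\mu_k)$ we put
\[ \langle\sigma,\alpha\rangle=\sum_v\inv_v\sigma_v^*\alpha . \]
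The sum is finite, and is zero if $\alpha$ comes from $\Br K$. Its terms are unchanged when $\sigma_v$ and $D_v$ are conjugated by an element of $\GG$.

\begin{Definition}
The class $\alpha$ is {\em unramified} if, for almost all $v$, we have $\sigma_v^*\alpha=0$ for every local section $\sigma_v$. An adelic section is {\em unobstructed} if it is orthogonal to all unramified classes, for all $k$. If $\Omega\supset L(\mu_k)$ is Galois over $K$, we say $\alpha$ has {\em level} $\Omega$ if $[g,u]_\alpha=0$ for all $g\in G_\Omega$ and $u\in N$.
\end{Definition}

By reciprocity, the restrictions of a solution form an unobstructed adelic section. Part (i) of the next lemma is Bogomolov's criterion \cite{Bo}.

\begin{Lemma}\label{level}
Let $\alpha\in H^2(\GG,\mu_k)$.
\begin{enumerate}
\item Suppose $\alpha$ is unramified. Let $u\in N$ with $u^e=1$, and let $g\in\GG$ commute with $u$ and fix $\mu_{ke}$. Then $[g,u]_\alpha=0$.
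\item If $\alpha$ has level $L$, then $\alpha=[\beta-\gamma]$ with $\beta\in C^2(H,\mu_k)$ and $\gamma\in C^2(G_K,\mu_k)$. The cocycle $d\beta=d\gamma$ is inflated from $\Gamma$.
\item Suppose $\alpha$ is unramified, $2|N|^2$ divides $n$, and $\mu_{n^2}\subset L$. Then in $H^2(\GG,\mu)/\Br K$ the class $\alpha$ agrees with an unramified class of level $L$ in $H^2(\GG,\mu_n)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) Enlarge $L$ so that it contains $\mu_{ke}$ and $\alpha$ comes from $H$. Infinitely many $v$ have a Frobenius element with the same image in $\Gamma$ as $g$. Apply (\ref{tame}) to $F_v\mapsto g$, $\tau_v\mapsto u$.

(ii) Let $\widetilde N\subset\widetilde\GG$ be the extensions defined by $\alpha$. By hypothesis the action of $\GG$ on $\widetilde N$ factors through $H$. Choose set-theoretic sections $u\mapsto\tilde u$ of $\widetilde N\to N$ and $s$ of $H\to\Gamma$, and for $g\in G_K$ a lift $\tilde g$ of $(s(g),g)$. Then $\tilde g_1\tilde g_2=\tilde f\,\widetilde{g_1g_2}$ up to a root of unity $-\gamma(g_1,g_2)$, where $f=s(g_1)s(g_2)s(g_1g_2)^{-1}$. So the cocycle of the section $(us(g),g)\mapsto\tilde u\tilde g$ is $\beta-\gamma$, where $\beta$ is computed from the action of $H$ on $\widetilde N$. The cocycle $d\beta=d\gamma$ factors through both $H$ and $G_K$, hence through $\Gamma$.

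(iii) By the Hochschild--Serre spectral sequence, $|N|^2\alpha$ comes from $\Br K$. Since $2\Br K$ is divisible, we may subtract an element of $\Br K$ to get $n\alpha=0$. Then $\alpha$ comes from $H^2(\GG,\mu_n)$, and (i) gives its level.
\end{proof}

\subsection{Wreath products}

We need the following form of a theorem of Nakaoka \cite{Na}. Let $\Pi$ act on a finite set $I$ and on $\mu_k$. Put $B=(\Z/m)^I$, where $k$ divides $m$, and $\Alt^i=\Hom(\bigwedge^i\Z^I,\mu_k)$.

\begin{Lemma}\label{wreath}
The Hochschild--Serre filtration splits, giving
\[ H^j(B\rtimes\Pi,\mu_k)=\textstyle\bigoplus_i H^{j-i}(\Pi,H^i(B,\mu_k)). \]
Here $H^i(B,\mu_k)$ is a sum of copies of $\mu_k$ indexed by the multidegrees $d\in\Z_{\ge0}^I$ with sum $i$. The multidegrees in $\{0,1\}^I$ give the summand $\Alt^i$. The splitting is natural in $\Pi$, and for inclusion of and projection to $\Pi$-stable subsets of $I$. Pulling back to $\Z^I\rtimes\Pi$ retains exactly the summands $\Alt^i$. If $m=k^2$, then a class pulled back from $(\Z/k)^I\rtimes\Pi$ lies in these summands.
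\end{Lemma}

\begin{proof}
Let $P$ be the periodic resolution for $\Z/m$. Then $\Hom_B(P^{\otimes I},\mu_k)$ is a complex of $\Pi$-modules whose hypercohomology is $H^*(B\rtimes\Pi,\mu_k)$. Its differentials are multiples of $m$, hence zero. For $\Z$ use the resolution of length one. The comparison map for $\Z/k^2\to\Z/k$ is multiplication by $k^{\lfloor j/2\rfloor}$ in degree $j$.
\end{proof}

\section{Small solutions}\label{sec:state}

\subsection{Statement of results}

\begin{Theorem}\label{main}
Let $H\to\Gal(L/K)$ be an embedding problem with $H$ solvable, $\sigma$ an unobstructed adelic section, and $S$ a finite set of places containing those ramified in $L$. Then there is a surjective solution which is $N$-conjugate to $\sigma_v$ at each $v\in S$, which is ramified at no more than $C$ places outside $S$, and whose field $M$ satisfies $d_M\le(2\,d_L\|S\|)^C$. The constant $C$ depends only on $|H|$ and $[K:\Q]$.
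\end{Theorem}

Theorem~\ref{thm1} follows on taking $L=K$, and for $\sigma$ the restrictions of any solution.

The existence of solutions, with no bound, was proved by Neukirch \cite{Ne} for solvable kernels of order prime to the number of roots of unity in $L$. Jarden and Ramiharimanana \cite{JR} bounded the number of ramified primes in that case. Supersolvable kernels were treated by Harpaz and Wittenberg \cite{HW}, and solvable kernels by Demeio \cite{De}. Polynomial bounds were obtained for cyclic groups by Song Wang \cite{Wa2}. For groups with a regular realisation over $K(t)$, and unramified conditions at large primes, they follow from the specialisation method of D\`ebes and Ghazi \cite{DG}; see also \cite{Mo}. Regular realisations over number fields are not known for all solvable groups.

The plan of our proof is that of \cite{HW} and \cite{De}. One lifts through an abelian quotient of $N$, varies the lift in a family given by an induced module, and looks for a member that is again unobstructed. In particular the use of triple differences, R\'edei symbols and a counting lemma of Smith \cite{Sm} in Section~\ref{sec:cubic} is due to Demeio, who also uses Nakaoka's theorem. To obtain a polynomial bound we need a construction with a bounded number of auxiliary primes, however large $S$ and the class groups involved may be. Each prime must moreover be specified in an abelian extension, of small conductor, of a field of bounded degree. We arrange this by working throughout with cochains on finite groups. The theorems of \cite{HW} and \cite{De} are not used.

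\subsection{Proof of the main theorem}\label{sec:proof}

Put $X=2\,d_L\|S\|$. From now on {\em bounded} means bounded in terms of $|H|$ and $[K:\Q]$. A finite set of places $T$ is {\em small} if $|T\setminus S|$ and $\log\|T\|/\log X$ are bounded. An extension of $K$ is {\em small} if it has bounded degree and is unramified outside a small set. Its discriminant is then at most a bounded power of $X$, by the usual bound for the different. A homomorphism or cocycle is {\em small} if it factors through a small Galois extension.

Put $n=4|N|^2$ and $m=n^2$. We enlarge $L$ so that $\mu_{m^2}\subset L$, and add to $S$ the infinite places and those dividing $n$.

\begin{Proposition}\label{step}
Let $H\to\Gamma=\Gal(L/K)$ be an embedding problem with $H$ solvable of bounded order, $L$ small, $\mu_{m^2}\subset L$, and $4|N|^2$ dividing $n$. Let $\sigma$ be an unobstructed adelic section. Let $A=N/N_1$ be a chief factor of $H$, and $E=H/N_1$. Then there is a small lift $\psi:G_K\to E$, and an adelic section $\sigma'$ of $\GG_\psi=H\times_EG_K$, such that
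\begin{enumerate}
\item $\sigma'_v$ is $N$-conjugate to $\sigma_v$ for all $v\in S$;
\item if $\psi$ is surjective then $\sigma'$ is unobstructed.
\end{enumerate}
\end{Proposition}

The proposition is proved in Section~\ref{sec:step}.

\begin{proof}[Proof of Theorem~\ref{main}]
For each $u\in N$ add to $S$ a new small place $v$ split completely in $L$ (Lemma~\ref{linnik}), and replace $\sigma_v$ by the unramified section $F_v\mapsto u$. By Lemmas~\ref{level}(iii) and~\ref{formal}(i), $\sigma$ remains unobstructed. Now apply Proposition~\ref{step} along a chief series of $H$ through $N$. The image of the original group $G_L$ under each lift meets every conjugacy class of the corresponding quotient of $N$. So by Jordan's lemma each lift is surjective, and the induction continues. There are boundedly many steps, so the last lift is small.
\end{proof}

\section{Auxiliary primes}\label{sec:aux}

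In this section $\Omega/K$ is a small Galois extension, and $T$ is a small set containing the infinite places, the places ramified in $\Omega$, and those dividing the orders of the modules and kernels under discussion. These orders are always bounded.

\subsection{Abelian problems}

Our only analytic input is Weiss' form of Linnik's theorem \cite{We}, \cite[Theorem 1.1]{TZ}. Let $F'/F$ be an abelian extension of number fields whose characters have conductors of norm at most $Q$. Then each element of $\Gal(F'/F)$ is the Frobenius of a prime of $F$ which is unramified in $F'$ and has prime norm at most $c_1(d_FQ)^{c_2}$. Here $c_1$ depends only on $[F:\Q]$ and $c_2$ is absolute.

\begin{Lemma}\label{linnik}
Let $F$ be small, and $F'/F$ abelian of bounded exponent and unramified outside $T$. Then each element of $\Gal(F'/F)$ is the Frobenius of a prime of prime norm lying over a small place $v\notin T$. In particular each element of $\Gal(\Omega/K)$ is a Frobenius at a small place outside $T$.
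\end{Lemma}

\begin{proof}
Let $d$ be the product of the rational primes below $T$. For a suitable bounded $c$, every prime of $F$ dividing $d$ ramifies in $F(\mu_{d^c})$. Apply Weiss' theorem to $F'(\mu_{d^c})/F$, whose conductors have norm at most a bounded power of $X$. For the last statement take for $F$ the fixed field of the given element.
\end{proof}

The degree of $F'/F$ need not be bounded. This is what allows a few primes to deal with all the conditions at $T$ at once.

\begin{Lemma}\label{approx}
Let $A$ be a $\Gal(\Omega/K)$-module killed by $e$, with module generators $a_1,\dots,a_r$, and suppose $\mu_{e^2}\subset\Omega$. Let $\xi_v\in H^1(K_v,A)$ be classes, almost all unramified, such that $(\xi_v)$ is orthogonal to $H^1(\Omega/K,A^\vee)$. Then there are distinct small places $q_1,\dots,q_r\notin T$, split completely in $\Omega$, and $\eta\in H^1(K,A)$, such that $\eta_v-\xi_v$ is zero for $v\in T$, takes the value $a_l$ on $\tau_{q_l}$ for $v=q_l$, and is unramified for all other $v$.
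\end{Lemma}

\begin{proof}
Let $V\subset H^1(K,A^\vee)$ be the group of classes unramified outside $T$. Let $W$ be the Galois group of the maximal abelian extension of $\Omega$ of exponent $e$ unramified outside $T$. The map $V\to\Hom(W,\mu_e)^r$ given by $c\mapsto(c(\cdot)(a_l))_l$ has kernel $H^1(\Omega/K,A^\vee)$. So there are $g_l\in W$ with
\[ \textstyle\sum_v\inv_v(c\cup\xi_v)=-\sum_l c(g_l)(a_l)\qquad\text{for all }c\in V. \]
By Lemma~\ref{linnik} choose places $q_l$, and decomposition groups, with Frobenius $g_l$. Add to $\xi_{q_l}$ the homomorphism $F_{q_l}\mapsto0$, $\tau_{q_l}\mapsto a_l$. By (\ref{tame}) the new family is orthogonal to $V$. By Poitou--Tate duality it is the sum of a global class and an element of the compact group $\prod_{v\notin T}H^1_{\rm nr}(K_v,A)$.
\end{proof}

\begin{Lemma}\label{kill}
Let $A$ be a $\Gal(\Omega/K)$-module killed by $e$.
\begin{enumerate}
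\item If an embedding problem over $\Omega$ with kernel $A$ has a solution, then it has a small one. Its restrictions may be prescribed on any small set $T'$ of finite places split completely in $\Omega(\mu_{e^2})$.
\item There is a small Galois extension $\Omega[A]\supset\Omega$ such that each class in $H^2(\Omega/K,A)$ that vanishes in $H^2(K,A)$ vanishes in $H^2(\Omega[A]/K,A)$. Each $G_K$-equivariant homomorphism $G_\Omega\to A$ agrees on $G_{\Omega[A]}$ with a cocycle $G_K\to A$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) We may assume that $\mu_{e^2}\subset\Omega$, that $T'\subset T$, and that every element of $\Gal(\Omega/K)$ is a Frobenius at a place of $T\setminus T'$. Take any solution. For $v\in T'$ let $\xi_v$ twist it to the prescribed local section, and for $v\notin T$ to an unramified one. A class in $H^1(\Omega/K,A^\vee)$ that vanishes on $T\setminus T'$ vanishes at every place. So by local duality we can choose $\xi_v$ for $v\in T\setminus T'$ in such a way that Lemma~\ref{approx} applies. Now twist the solution by $\eta$.

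(ii) Take the compositum of small solutions for all the classes concerned. The last statement follows by inflation-restriction.
\end{proof}

\subsection{The formal lemma}

The next lemma is a quantitative version of Harari's formal lemma \cite{Ha}.

\begin{Lemma}\label{formal}
Let $\GG$ come from an embedding problem over $\Omega$, and let $\CA\subset H^2(\GG,\mu_k)$ be a group of classes of level $\Omega$.
\begin{enumerate}
\item For $v\notin T$ and $\alpha\in\CA$, the value $\inv_v\sigma_v^*\alpha$ is the same for all unramified $\sigma_v$. If $\alpha$ is unramified, it is the same for all $\sigma_v$.
\item Suppose $\sigma$ is orthogonal to the unramified classes in $\CA$. Then there is an adelic section which equals $\sigma$ on $T$, is unramified outside a small set, and is orthogonal to $\CA$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Write $\alpha=[\beta-\gamma]$ as in Lemma~\ref{level}(ii), and let $v\notin T$. The unramified quotient $\widehat\Z$ of $D_v$ has cohomological dimension one, so on it $d\beta=d\gamma_0$ for some $\gamma_0$. Then $\inv_v\sigma_v^*\alpha$ is the sum of $\inv_v(\gamma_0-\gamma)$, which does not depend on $\sigma_v$, and
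\[ \delta(\sigma_v)(\alpha)=\inv_v(\sigma_v^*\beta-\gamma_0). \]
The latter is zero if $\sigma_v$ is unramified. As it depends only on $\beta$, the characters $\delta(\sigma_v)$ of $\CA$ generate a group $\Delta$ of bounded order.

The map $D_v\to H$ factors through $\mu_{|N|}\rtimes\widehat\Z$. The class of $\sigma_v^*\beta-\gamma_0$ on $\mu_{k|N|}\rtimes\widehat\Z$ therefore vanishes on $\mu_{k|N|}$, and its invariant is read off in $H^1(\widehat\Z,\Hom(\mu_{k|N|},\mu_k))=\Z/k$. So the set of characters arising at $v$ depends only on the Frobenius class of $v$ in $\Omega(\mu_{k|N|})$. Each character thus arises at infinitely many places. Hence the common kernel of $\Delta$ is the group of unramified classes in $\CA$, which proves (i).

For (ii), first make $\sigma$ unramified outside $T$. By (i) the character $\langle\sigma,\cdot\rangle$ still kills the unramified classes, so it lies in $\Delta$. Its negative is a sum of boundedly many characters $\delta(\sigma_v)$, and Lemma~\ref{linnik} realises these at distinct small places.
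\end{proof}

\subsection{Primes with cyclic decomposition group}

The pigeonhole argument in the next proof goes back to Shafarevich; compare \cite[Theorem 13]{SW}.

\begin{Lemma}\label{spin}
Let $F\subset\Omega$ be Galois over $K$ with $\mu_{m^2}\subset F$, and let $B$ be the free $(\Z/m)[\Gal(F/K)]$-module on one generator $b$. Let $z_v\in H^1(K_v,B)$, for $v\in T$, satisfy
\begin{equation}\label{orth}
\textstyle\sum_{v\in T}\inv_v z_v^*\alpha=0\qquad\text{for all }\alpha\in H^2(B\rtimes\Gal(\Omega/K),\mu_m).
\end{equation}
Then there is $z\in H^1(K,B)$ with these restrictions, and a non-empty small set $R(z)$ of places outside $T$, split completely in $\Omega$, such that $z$ is unramified outside $T\cup R(z)$ and
\[ z(\tau_r)=b,\qquad z(F_r)=0\qquad(r\in R(z)) \]
for suitable choices of $D_r$ and $F_r$.
\end{Lemma}

\begin{proof}
Let $\Lambda$ be the dual of the group of equivariant bilinear maps $f:B\times B\to\mu_m$. Write $u\otimes u'\in\Lambda$ for evaluation at $(u,u')$, and $*$ for the involution swapping the factors. The map $u\mapsto u\otimes b$ is an isomorphism $B\to\Lambda$.

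We construct classes $z_1,z_2,\dots$ and distinct small places $r_1,r_2,\dots$, split completely in $\Omega$. The class $z_i$ has the given restrictions on $T$, is unramified outside $T\cup\{r_i\}$, and has $z_i(\tau_{r_i})=b$. This is possible by Lemma~\ref{approx}, whose hypothesis is (\ref{orth}) for the classes $c\cup x$. Put $s_{ij}=z_i(F_{r_j})\otimes b$. Since $r_j$ splits in $\Omega$, we may prescribe $s_{ij}$ freely for $j<i$ when choosing $z_i$.

For $i\ne j$ apply reciprocity to $f(z_i\cup z_j)$. The places in $T$ contribute nothing, by (\ref{orth}) for $f(x\cup x)$. So (\ref{tame}) gives $s_{ij}=s_{ji}^*$.

By Lemma~\ref{wreath} each alternating $f$ is the commutator pairing on $B$ of a class $\alpha$ as in (\ref{orth}). Reciprocity for $z_i^*\alpha$ shows that $s_{ii}$ kills $f$. So $s_{ii}$ lies in the subgroup generated by the elements $u\otimes u$. Expanding $u$ in the standard basis, we see that $s_{ii}=w_i+w_i^*$ for some $w_i\in\Lambda$, up to a multiple of $b\otimes b$. We remove this multiple by multiplying $F_{r_i}$ by a power of $\tau_{r_i}$.

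Call $w_i$ the colour of $i$. When choosing $z_i$, consider each colour $w$ in turn, and let $j_1<\dots<j_l$ be the earlier indices of that colour. Prescribe $s_{ij_l}=-w$, prescribe $s_{ij_1}=-w^*$ if $l=m$, and prescribe zero in all other cases. After at most $m|\Lambda|+1$ steps some colour $w$ occurs $m+1$ times. Arrange the set $I$ of these indices in a cycle, in increasing order. For $i,j\in I$ the element $s_{ij}$ is $w+w^*$ if $i=j$, is $-w$ if $i$ follows $j$, is $-w^*$ if $i$ precedes $j$, and is zero otherwise. So $\sum_{i\in I}s_{ij}=0$ for each $j\in I$, and we may take $z=\sum_{i\in I}z_i$.
\end{proof}

\section{The inductive step}\label{sec:step}

We now prove Proposition~\ref{step}, keeping its notation.

\subsection{A first lift}

The modules $A$ and $A^\vee$ are irreducible, and $G_K$ acts on each through a solvable group. If a non-trivial solvable group acts faithfully and irreducibly on a finite module, then a minimal normal subgroup has order prime to the module and no non-zero fixed vector, so $H^1$ vanishes. Hence $\Sha^1(K,A)$ and $\Sha^1(K,A^\vee)$ are zero, and
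\begin{equation}\label{sha}
\Sha^2(K,A)=\Sha^2(K,A^\vee)=0.
\end{equation}

\begin{Lemma}\label{invol}
There is a small Galois extension $L_1\supset L$ such that each involution in $\Gamma_1=\Gal(L_1/K)$ maps to the identity or to a complex conjugation in $\Gamma$.
\end{Lemma}

\begin{proof}
Let $s\in\Gamma$ be an involution that is not a complex conjugation, and write $F=L^s$ and $L=F(\sqrt d)$. Then $F$ is totally imaginary. It contains $\sqrt2$, since $\mu_{16}\subset L$. If $\sqrt{-1}\notin F$ we may take $d=-1$. In either case the quaternion algebra $(d,-1)$ splits over $F$, so $L/F$ embeds in a cyclic quartic extension. By Lemma~\ref{kill}(i), applied over $F$, we may take this to be small. No element of its Galois group above $s$ is an involution. Let $L_1$ be the Galois closure of the compositum of $L$ and these fields.
\end{proof}

Put $L_2=L_1[A^\vee]$. By Lemma~\ref{formal} we may assume that
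\begin{equation}\label{balanced}
\langle\sigma,\alpha\rangle=0\quad\text{for all $\alpha\in H^2(\GG,\mu_{m^2})$ of level $L_2$,}
\end{equation}
and that $\sigma$ and $L_2$ are unramified outside a small set $T_1\supset S$.

By (\ref{sha}) there is a lift $G_K\to E$. It identifies $\GG/N_1$ with $A\rtimes G_K$, and so $\sigma$ gives classes $\xi_v\in H^1(K_v,A)$. For $c\in H^1(L_2/K,A^\vee)$ the class $c\cup x$ has level $L_2$. So Lemma~\ref{approx} applies. It gives a small lift $\psi_0:G_K\to E$ which matches $\sigma$ on $T_1$ and is unramified outside $T_1\cup Q$, where $Q$ is a small set of places outside $T_1$, split completely in $L_2$.

On $T_1$ we conjugate $\sigma_v$ by $N$ so that it lifts $\psi_0$. Outside $T_1\cup Q$ we replace it by an unramified lift of $\psi_0$, and on $Q$ by the trivial map to $H$. By Lemma~\ref{formal}(i) this preserves (\ref{balanced}).

Let $B$ be the free $(\Z/m)[\Gamma_1]$-module on one generator $b$, and fix a surjection $B\to A$, written $u\mapsto\bar u$, with kernel $J$. Put
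\[ \WW=B\rtimes G_K,\qquad \GG'=H\times_E\WW, \]
where $\WW\to E$ is $(u,g)\mapsto\bar u\psi_0(g)$. Let $\Omega$ be the compositum of $L_2$ and the field of $\psi_0$. Then $\GG'$ comes from an embedding problem over $\Omega$ with kernel $N\times_AB$, and $\GG'/J=\GG$. We lift $\sigma$ to an adelic section $\hat\sigma$ of $\GG'$ by taking the $B$-component to be zero outside $Q$, and a homomorphism lifting $-\psi_0$ at $q\in Q$. Such a homomorphism exists since $D_q^{\rm ab}/m\cong(\Z/m)^2$.

\subsection{The obstruction}

Let $\HH$ be the group of cochains $\beta\in C^2(H,\mu_n)$ such that $d\beta$ is inflated from a cocycle $c_\beta$ on $E$. It has bounded order. Let $\psi:G_K\to E$ be a lift and $\sigma'$ an adelic section of $\GG_\psi$. Then $\psi^*c_\beta$ is locally trivial, so equals $d\gamma$ for some cochain $\gamma$ on $G_K$. We put
\[ \lambda(\psi,\sigma')(\beta)=\textstyle\sum_v\inv_v({\sigma'_v}^*\beta-\gamma). \]
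This does not depend on $\gamma$; it is an arithmetic Chern--Simons invariant in the sense of \cite{Ki}. By Lemma~\ref{level}, to prove Proposition~\ref{step} it suffices to find $\psi$ small and $\sigma'$ satisfying (i), with $\lambda(\psi,\sigma')=0$.

Suppose $a\in A^{D_v}$ is the image of $u\in N$. Then $u\sigma'_vu^{-1}$ also lifts $\psi$. We apply to $\beta$ the standard homotopy between the identity and conjugation by $u$. This shows that replacing $\sigma'_v$ by $u\sigma'_vu^{-1}$ changes $\lambda(\beta)$ by the invariant, up to sign, of the cocycle
\[ (g,h)\mapsto c_\beta(a,\psi g,\psi h)-c_\beta(\psi g,a,\psi h)+c_\beta(\psi g,\psi h,a). \]
Call this change $\varepsilon_v(a,\beta)$. It does not depend on $\sigma'_v$, so it is additive in $a$. The cocycle represents the second component of the pull-back of $c_\beta$ to
\[ H^3(\Z\times D_v,\mu_n)=H^3(D_v,\mu_n)\oplus H^2(D_v,\mu_n) \]
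along $(k,g)\mapsto a^k\psi(g)$, and the first component is zero. So $\varepsilon_v(a,\beta)$ vanishes if and only if this pull-back does, and it depends only on the $A$-conjugacy class of $\psi|_{D_v}$.

Pulling $c_\beta$ back along homomorphisms $\Z^3\to A$ defines an equivariant alternating trilinear form $t_\beta:A^3\to\mu_n$. With $\varepsilon_v$ computed for $\psi_0$, we put
\[ \HH_1=\{\beta\in\HH:\varepsilon_v(\cdot,\beta)=0\text{ for all }v\in T_1\},\qquad \HH_2=\{\beta\in\HH_1:t_\beta=0\}. \]
We make $\lambda$ vanish first on $\HH_2$, then on $\HH_1$, and finally on $\HH$.

\subsection{Classes with no cubic part}

\begin{Lemma}\label{vanish}
If $\beta\in\HH_2$ then $c_\beta$ vanishes in $H^3(\WW,\mu_n)$.
\end{Lemma}

\begin{proof}
The map $B\to A$ factors as $B\to B_0\to(\Z/n)[\Gamma]\to A$, where $B_0=(\Z/m)[\Gamma]$ has basis $(e_i)_{i\in\Gamma}$. By Lemma~\ref{wreath} the pull-back of $c_\beta$ to $B_0\rtimes G_K$ is $c_0+c_1+c_2+c_3$, with $c_i\in H^{3-i}(K,\Alt^i)$. Since $t_\beta=0$ we have $c_3=0$.

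By Shapiro's lemma $c_2$ has one component for each orbit of pairs $\{i,j\}\subset\Gamma$. It lies in $H^1(\Pi,\mu_n\otimes{\rm sign})$, where $\Pi\subset G_K$ is the stabiliser of the pair. Its restriction to $G_L$ is $g\mapsto\pm t_\beta(\bar e_i,\bar e_j,\psi_0(g))=0$. So it is inflated from $\Pi/G_L$, a group of order at most~$2$.

Suppose that $\Pi/G_L$ is the image of the decomposition group $D$ of a real place. Then $D$ swaps $e_i$ and $e_j$. Since $\beta\in\HH_1$, the class $c_\beta$ vanishes on the subgroup $\Z(e_i+e_j)\times D$ of $(\Z e_i\oplus\Z e_j)\rtimes D$. Restriction to this subgroup is injective on $H^3$. Indeed it is restriction in $D$-equivariant cohomology from a $2$-torus to its diagonal, and $D$ acts freely on the complementary surface. So $c_\beta$ vanishes on the larger group, and by Lemma~\ref{wreath} this component of $c_2$ is zero.

Now pull back further to $\WW$. The product of the $i$th and $j$th coordinates on $B_0$ becomes a sum of products of distinct coordinates on $B$. So the components of the new class in $H^1(K,H^2(B,\mu_n))$ are zero or are restrictions of components of $c_2$ to stabilisers of pairs in $\Gamma_1$. By Lemma~\ref{invol} the image of such a stabiliser in $\Gamma$ is trivial or generated by a complex conjugation. So all these components vanish. The term $\psi_0^*c_\beta\in H^3(K,\mu_n)$ vanishes because $\psi_0$ lifts to $H$ at the real places.

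There remains a term $c\in H^2(K,\Hom(B,\mu_n))$. The module is free over $(\Z/n)[\Gamma_1]$, so it suffices to show that $c$ is locally trivial, and at infinite places this is automatic. At a finite place, $B^{D_v}\to(B/n)^{D_v}$ is surjective, so by local duality we must show that $c(u)\in H^2(D_v,\mu_n)$ is zero for each $u\in B^{D_v}$. This is the second component of the pull-back of $c_\beta$ to $\Z\times D_v$ along $(k,g)\mapsto\bar u^k\psi_0(g)$. For $v\in T_1$ it vanishes by hypothesis. For $v\in Q$ the map factors as $\Z\times D_v\to(\Z/m)^3\to A$, and $c_\beta$ vanishes on $(\Z/m)^3$ by Lemma~\ref{wreath}, since $t_\beta=0$. For all other $v$ it factors through $\Z\times\widehat\Z$, which has no $H^3$.
\end{proof}

Put $\Omega_1=\Omega[B^\vee]$. Let $\CA\subset H^2(\GG',\mu_m)$ consist of the classes of level $\Omega_1$ of the form $[\beta-\gamma]$, where $\beta\in\HH_2$ and $\gamma\in C^2(\WW,\mu_m)$ satisfies $d\gamma=c_\beta$.

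Every $\beta\in\HH_2$ occurs in this way. Indeed Lemma~\ref{vanish} gives a cochain $\gamma$. The commutator pairing of $\beta-\gamma$ between $G_\Omega$ and $N\times_AB$ involves only $\gamma$, so it is an equivariant homomorphism $G_\Omega\to B^\vee$. By Lemma~\ref{kill}(ii) we can make it vanish on $G_{\Omega_1}$ by adding to $\gamma$ a cocycle $c\cup x$ with $c\in H^1(K,B^\vee)$.

\begin{Lemma}\label{descent}
If $\alpha=[\beta-\gamma]\in\CA$ is unramified, then $\langle\hat\sigma,\alpha\rangle=0$.
\end{Lemma}

\begin{proof}
The group $J$ is central in the preimage of $G_{L_1}$ in $\GG'$. So by Lemma~\ref{level}(i) the extension of $J$ defined by $\alpha$ is abelian, and $\GG'$ acts on it through $\Gamma_1$. After enlarging the coefficients to $\mu_{m^2}$ it splits as an extension of groups. It therefore has a class $s\in H^1(\Gamma_1,J^\vee)$. Twisting a local section by $\zeta\in H^1(K_v,J)$ changes the pull-back of $\alpha$ by $\pm s\cup\zeta$.

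Let $\partial s\in H^2(\Gamma_1,A^\vee)$ be the boundary for $0\to A^\vee\to B^\vee\to J^\vee\to0$. We claim that $\partial s$ is locally trivial. Outside $T_1$ this holds because $L_1$ is unramified. Let $v\in T_1$ and $a\in A^{D_v}$, and choose $(u,u')\in N\times_AB$ above $a$. The local sections $(\sigma_v,0)$ and $(u\sigma_vu^{-1},0)$ give the same pull-back of $\alpha$, since $\varepsilon_v(a,\beta)=0$. Conjugating the second by $(u,u')^{-1}$ gives the twist of the first by $\partial a:g\mapsto gu'-u'$. Hence $\partial s\cup a=\pm s\cup\partial a=0$, and the claim follows by local duality.

By (\ref{sha}) and the choice of $L_2$, the class $s$ lifts to $\tilde s\in H^1(L_2/K,B^\vee)$. The extension of $J$ defined by $\tilde s\cup x$ is an extension of Galois modules with class $s$. So the one defined by $\alpha-\tilde s\cup x$ splits equivariantly, and $\alpha-\tilde s\cup x$ is inflated from a class $\alpha_1\in H^2(\GG,\mu_{m^2})$.

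Lifts to $\GG'$ of $g\in G_{L_2}$ and $u\in N$ commute. Their commutator is zero for $\alpha$ by Lemma~\ref{level}(i), and for $\tilde s\cup x$ because $\tilde s(g)=0$. So $\alpha_1$ has level $L_2$, and $\langle\sigma,\alpha_1\rangle=0$ by (\ref{balanced}). Finally $\langle\hat\sigma,\tilde s\cup x\rangle=0$, since $x$ pulls back to zero outside $Q$ and $\tilde s$ vanishes on $Q$.
\end{proof}

By Lemma~\ref{formal} we may now alter $\hat\sigma$ outside $T_1$ so that it is orthogonal to $\CA$, and so that $\hat\sigma$ and $\Omega_1$ are unramified outside a small set $T_2\supset T_1$. Let $z_v\in H^1(K_v,B)$ be the $B$-component of $\hat\sigma_v$. The classes in $\CA$ with $\beta=0$ show that (\ref{orth}) holds for $T_2$ and $\Omega_1$.

Call a cocycle $z:G_K\to B$ {\em good} if it restricts to the classes $z_v$ on $T_2$, and each other place $r$ where it ramifies splits completely in $\Omega_1$ and has $z(\tau_r)=b$ and $z(F_r)=0$. Lemma~\ref{spin} supplies a small good cocycle.

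Fix $u_0\in N$ above $\bar b$. Given a good cocycle $z$, we form an adelic section of $\GG'$ above $z$ as follows. On $T_2$ we take conjugates of the $\hat\sigma_v$. At the other ramified places we take $F_r\mapsto1$, $\tau_r\mapsto(u_0,b)$. Elsewhere we take unramified lifts. By (\ref{tame}) the characters $\delta$ in the proof of Lemma~\ref{formal} vanish at the places $r$, so this section is orthogonal to $\CA$. Its $H$-component is an adelic section $\sigma^z$ for the lift $\psi^z=\bar z\psi_0$. Since $[\beta-\gamma]$ restricts to $[\beta-z^*\gamma]$, we conclude that
\begin{equation}\label{H2}
\lambda(\psi^z,\sigma^z)\text{ vanishes on }\HH_2\text{ for every good }z.
\end{equation}

\subsection{The cubic part}\label{sec:cubic}

\begin{Lemma}\label{cubic}
There is a small good cocycle $z$, and a choice of $\sigma^z$, such that $\lambda(\psi^z,\sigma^z)$ vanishes on $\HH_1$.
\end{Lemma}

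\begin{proof}
Let $U$ be the dual of $\HH_1/\HH_2$. For $f:\{0,\dots,h\}^3\to U$ and $1\le i,j,k\le h$, let $\Delta f(i,j,k)$ be the alternating sum of $f$ over $\{0,i\}\times\{0,j\}\times\{0,k\}$. Choose a bounded $h$ with $(|U|-1)^{(h+1)^3}<|U|^{h^3}$. By counting there is a function $g_0:\{1,\dots,h\}^3\to U$ such that every $f$ with $\Delta f=g_0$ has a zero. We construct a grid of good cocycles on which $\lambda$ has triple difference $g_0$.

Start with a small good cocycle $z$. Let $\Omega_2$ be the field it cuts out over $\Omega_1$, and $T_3=T_2\cup R(z)$. Apply Lemma~\ref{spin} $2h$ times with zero local conditions, obtaining $y_1,\dots,y_h,y'_1,\dots,y'_h$. We begin with $T_3$ and $\Omega_2$, and each time enlarge these by the places and the field just found. Each cocycle then vanishes on $R(y)$ for every other cocycle $y$. Looking at inertia groups, we see that together they map $G_{\Omega_2}$ onto $B^{2h}$.

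Let $Y=(B\otimes B)^{h^2}$, a free $(\Z/m)[\Gamma_1]$-module. The class $(y_i\cup y'_j)\in H^2(K,Y)$ is locally trivial, hence zero. Choose new small places $q_l$ split completely in all the fields so far, one for each element of a $\Z/m$-basis of $Y$. By Lemma~\ref{kill}(i) there is a cochain $\kappa=(\kappa_{ij})$, factoring through a small extension, such that $d\kappa_{ij}=y_i\cup y'_j$ and the $\kappa(\tau_{q_l})$ form this basis. Let $T_4$ consist of all the places used so far and those where $\kappa$ ramifies.

We apply Lemma~\ref{spin} $h$ more times in the same way, now starting from $T_4$ and including the field of $\kappa$, to obtain $y''_1,\dots,y''_h$. This time we ask that $y''_k$ be unramified at each $q_l$, with arbitrarily prescribed values $y''_k(F_{q_l})$, and zero at the other places of the set. We must check (\ref{orth}). By reciprocity and (\ref{tame}) the sum there is $\sum_l[y''_k(F_{q_l}),\tau_{q_l}]_\alpha$. For $u\in B$ the map $g\mapsto[u,g]_\alpha$ is a character of the Galois group over $L_1$ of the current field. The commutator of $g,g'\in G_{\Omega_2}$ is killed by all our cocycles, and $\kappa_{ij}$ maps it to $\pm(y_i(g)\otimes y'_j(g')-y_i(g')\otimes y'_j(g))$. These values generate $Y$, so $\tau_{q_l}$ is a product of commutators in that Galois group. Thus the sum is zero.

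All $3h$ cocycles together map $G_{\Omega_2}$ onto $B^{3h}$. So, after conjugating decomposition groups and local sections by elements of $G_{\Omega_2}$, we may assume that each cocycle vanishes identically on $D_v$ at every $v\in T_4$ where we required it to be trivial. Put $y_0=y'_0=y''_0=0$. Each cocycle $z+y_i+y'_j+y''_k$ is small and good, and we use the same local sections on $T_3$ for all of them. By (\ref{H2}), restricting $\lambda$ to $\HH_1$ gives a function $f(i,j,k)$ with values in $U$. We claim that
\begin{equation}\label{redei}
\Delta f(i,j,k)(\beta)=\pm\textstyle\sum_l t_\beta\bigl(\kappa_{ij}(\tau_{q_l})\otimes y''_k(F_{q_l})\bigr),
\end{equation}
with a universal sign, where $t_\beta$ is regarded as a map $B^{\otimes3}\to\mu_n$.

Let $\Pi=B^3\rtimes\Gal(\Omega_2/K)$, and let $\Theta:G_K\to\Pi$ be given by $(y_i,y'_j,y''_k)$. Pull $c_\beta$ back to $\Pi$ along $(u_1,u_2,u_3,g)\mapsto\bar u_1\bar u_2\bar u_3\psi^z(g)$. Let $\pi_\nu$ be the endomorphism of $\Pi$ killing the $\nu$th copy of $B$, and let $\Delta=\prod_\nu(1-\pi_\nu^*)$, an idempotent on cochains. By Lemma~\ref{wreath} its image on $H^3(\Pi,\mu_n)$ is the group of equivariant maps $B^{\otimes3}\to\mu_n$. Hence
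\[ \Delta c_\beta=\pm t_\beta(x_1\cup x_2\cup x_3)+d\eta, \]
and we may assume $\eta=\Delta\eta$. So $\eta$ vanishes on the image of each $\pi_\nu$. By the definition of $\lambda$,
\[ \Delta f(i,j,k)(\beta)=\textstyle\sum_v\inv_v\bigl(\beta_v-\Theta^*\eta\mp t_\beta(\kappa_{ij}\cup y''_k)\bigr), \]
where $\beta_v$ is the alternating sum of the pull-backs of $\beta$ by our eight local sections.

On $T_3\cup R(y_i)\cup R(y'_j)\cup R(y''_k)$ one of the three cocycles vanishes identically, and the eight local sections agree in pairs. So $\beta_v$ and $\Theta^*\eta$ are zero there. At all other places these cochains are unramified. The last term is unramified outside $T_4\cup R(y''_k)$. It is zero on $R(y''_k)$, where $\kappa$ vanishes, and on $T_4\setminus\{q_l\}$, where $y''_k$ vanishes. Since unramified classes have invariant zero, only the last term at the places $q_l$ contributes. Now (\ref{tame}) gives (\ref{redei}).

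The tensors $\sum_l\kappa(\tau_{q_l})\otimes y''_k(F_{q_l})$ are arbitrary elements of $Y\otimes B$, and $\beta\mapsto t_\beta$ is injective on $\HH_1/\HH_2$. So by (\ref{redei}) we can arrange that $\Delta f=g_0$. Then $f$ has a zero.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{step}]
Take $z$ as in Lemma~\ref{cubic} and put $\psi=\psi^z$. On $T_1$ the lift $\psi$ is $A$-conjugate to $\psi_0$, and $\sigma^z$ is $N$-conjugate to $\sigma$. The character $\lambda(\psi,\sigma^z)$ vanishes on $\HH_1$, the common kernel of the characters $\varepsilon_v(a,\cdot)$ for $v\in T_1$. So it equals $-\sum_{v\in T_1}\varepsilon_v(a_v,\cdot)$ for some $a_v\in A^{D_v}$. Conjugating each $\sigma^z_v$ by a lift of $a_v$ to $N$ gives an adelic section $\sigma'$ with $\lambda(\psi,\sigma')=0$.
\end{proof}

\section{Examples}\label{sec:ex}

\begin{proof}[Proof of Corollary~\ref{cor1}]
Take $\GG=G\times G_K$ and $L=K(\mu_{m^2})$, as in Section~\ref{sec:proof}. The trivial homomorphism gives an unobstructed adelic section. By Lemmas~\ref{level}(iii) and~\ref{formal}(i), it remains unobstructed when altered at finitely many finite places prime to $2|G|$. Now apply Theorem~\ref{main}.
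\end{proof}

\begin{Example}
Let $G$ be solvable and $y\ge2$. For each prime $p\le y$ not dividing $2|G|$, choose a Galois extension of $\Q_p$ whose group embeds in $G$. By Corollary~\ref{cor1} there is a totally real field $M$ with group $G$ over $\Q$, with these completions, and with $\log d_M=O_G(y)$. For unramified conditions this is the order of magnitude that a regular realisation of $G$ would give by \cite{DG}. If all the chosen extensions are ramified, it cannot be improved.
\end{Example}

\begin{Example}
Some hypothesis is needed at the bad places. Wang \cite{Wa1} showed that $2$ is never inert in a cyclic extension of $\Q$ of degree $8$. Theorem~\ref{thm1} applies at such places too. It shows that a Grunwald problem for a solvable group with no solution of discriminant at most $(2\,d_K\|S\|)^C$ has no solution at all.
\end{Example}

\end{document}
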